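# Infinitely Many Embedded Surfaces with Arbitrary Prescribed Mean Curvature in Generic Three-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ be any smooth function on a closed three-manifold. We prove that a generic metric admits infinitely many connected, closed, embedded surfaces with mean curvature $h$, and that these surfaces equidistribute. Nothing is assumed about the sign, the size or the zero set of $h$. This establishes the generic three-dimensional case of a conjecture of Gaspar and Marx-Kuo. We first join a random collection of spheres by small four-ended minimal surfaces, and then remove the self-intersections with a hierarchy of Scherk towers.

**Contents.** 1. Introduction. 2. Background. 3. Proof of Theorem 1.4. 4. Proof of Theorem 1.5. 5. Proof of Theorem 1.2 and Corollary 1.3. 6. Appendix.

## 1 Introduction

The volume spectrum of a closed Riemannian manifold is defined by min-max on the space of mod 2 cycles, and it obeys a Weyl law [LMN]. In dimensions three to seven, Marques–Neves [MN] and Song [So] used it to prove Yau's conjecture on the existence of infinitely many minimal hypersurfaces. For generic metrics, Irie–Marques–Neves [IMN] and Marques–Neves–Song [MNS] obtained density and equidistribution.

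A boundary $\partial\Omega$ with prescribed mean curvature (PMC) $h$ is a critical point of
$$\mathcal A^h(\Omega)=\operatorname{Area}(\partial\Omega)-\int_\Omega h .$$
Gaspar and Marx-Kuo proposed the corresponding version of Yau's conjecture.

**Conjecture 1.1** ([GM]). *Every $h\in C^\infty(M)$ is the mean curvature of infinitely many closed hypersurfaces.*

The volume spectrum exists because area does not distinguish $\Omega$ from its complement, and $\mathcal A^h$ lacks this symmetry. Zhou–Zhu [ZZ1, ZZ2] found one almost embedded solution for constant or generic $h$, and Bellettini–Wickramasekera [BW] did so for nonnegative $h$. Finitely many further solutions are known for small constants by Dey [De] and for large constants by Pacard–Xu [PX]. Mazurowski–Zhou [MZ] found two embedded spheres in the round three-sphere for suitably small $h$. The infinite families of [GM] require a strictly stable minimal hypersurface, a function $h$ that vanishes on it together with its normal derivative, and a bound on $\|h\|_{L^1}$.

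Gluing is the other source of infinite families of minimal surfaces. Chu–Stern [CS] doubled index one surfaces in generic three-manifolds. Kapouleas [K2] outlined a general desingularization of crossing minimal surfaces by Scherk towers, following the symmetric constructions in [Tr, K1]. He points out two limitations. The method does not apply to crossing surfaces of constant mean curvature, because the normals do not match, and it does not allow triple points.

This leads to two questions.

1. Can one desingularize a surface whose mean curvature switches between $h$ and $-h$ at each crossing, even when it has triple points?
2. Do such surfaces exist for an arbitrary $h$?

We answer both affirmatively, after a small change of the metric.

### 1.1 Main Results

Throughout, $M$ is a closed connected three-manifold. An *$h$-boundary* is the smooth embedded boundary of a domain, with mean curvature $h$ with respect to the outer normal. It is *nondegenerate* if $\Delta+|A|^2+\operatorname{Ric}(\nu,\nu)+\partial_\nu h$ has trivial kernel. Let $\mathfrak L_g$ be the probability measure on the bundle of tangent two-planes that is uniform both on $M$ and in the fibres.

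**Theorem 1.2.** *Let $h\in C^\infty(M)$ be arbitrary. For a $C^\infty$-Baire generic metric $g$ there are connected nondegenerate $h$-boundaries $Y_k$ with $\operatorname{Area}(Y_k)\to\infty$ and*
$$\frac1{\operatorname{Area}(Y_k)}\int_{Y_k}\varphi(x,T_xY_k)\longrightarrow\int\varphi\,d\mathfrak L_g\qquad\text{for every continuous }\varphi .$$

**Corollary 1.3.** *For a generic pair $(g,h)$ there are infinitely many connected embedded closed surfaces with mean curvature $h$, and their union is dense.*

The proof passes through *checkerboard $h$-surfaces*. These are immersed surfaces that bound a set $\Omega$ mod 2 and have mean curvature $h$ with respect to its outer normal. Such a surface is *decomposed* if it is cut into embedded pieces along curves that avoid the self-intersections. Both terms are made precise in Definition 2.1.

**Theorem 1.4.** *Suppose $g_0$ has no nonzero Killing field, and let $h\in C^\infty(M)$. There are metrics converging smoothly to $g_0$ that carry decomposed checkerboard $h$-surfaces whose areas tend to infinity and whose normalized varifolds tend to $\mathfrak L_{g_0}$.*

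**Theorem 1.5.** *Let $\Sigma$ be a decomposed checkerboard $h$-surface for $g$, and let $m\in\mathbb N$. There are smooth metrics converging to $g$ in $C^m$ that carry connected $h$-boundaries converging to $\Sigma$ as varifolds.*

**Remark 1.6.** Both theorems perturb the metric. We do not prove Conjecture 1.1 for every metric, or in higher dimensions.

### 1.2 Main Ideas

- We start with many random geodesic spheres of a fixed small radius. Each has the wrong mean curvature, but on average they form a stationary varifold.
- Where four spheres nearly pass through a point, we insert a tiny four-ended minimal surface. It acts as a spring between the four sheets.
- The springs make the collection behave like an elastic solid, which can carry the load $\pm h$. This gives Theorem 1.4.
- We merge the pieces two at a time, each time with much smaller Scherk towers. The curves resolved at any one step are embedded, so no model for a triple point is needed.
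- We minimize $\mathcal A^h$ in the directions across a tower and maximize over the positions of its handles. This replaces both symmetry and nondegeneracy.

Building closed surfaces from spheres and necks goes back to Kapouleas [K0], and assembling many equidistributed blocks is in the spirit of Kahn–Markovic [KM]. We use the inner–outer form of gluing, as in [dPKW], and the Gauss map description of Jacobi fields due to Montiel–Ros [MR]. The maximization is modelled on Birkhoff's construction of periodic billiard orbits.

### 1.3 Paper Organization

1. In §2 we define checkerboard surfaces and describe the two model surfaces.
2. In §3 and §4 we prove Theorems 1.4 and 1.5. These sections have independent notation.
3. In §5 we deduce Theorem 1.2 and Corollary 1.3.
4. In the appendix we prove the probabilistic lemma used in §3.

## 2 Background

### 2.1 Checkerboard surfaces

Let $\iota:\Sigma\to M$ be a $C^1$ immersion of a closed, possibly disconnected surface. A point is *simple* if no other point has the same image. Let $\Gamma$ be the set of non-simple points.

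The immersion is *transverse* if distinct points with the same image have distinct tangent planes. Then $\Gamma$ is a finite union of closed immersed $C^1$ curves, and the distance to the other sheets is bounded below by a multiple of $\operatorname{dist}(\cdot,\Gamma)$ near $\Gamma$. No condition is placed on triple points.

A *colouring* is a set $\Omega$ whose boundary mod 2 is $\iota_*[\Sigma]$. For a local unit normal $\nu$, put $H=\operatorname{div}\nu$. At a simple point let $\sigma=1$ if $\nu$ points out of $\Omega$, and $\sigma=-1$ otherwise. Quantities whose sign depends on $\nu$ are understood as normal sections.

**Definition 2.1.** A *checkerboard $h$-surface* is a coloured transverse immersion, of class $W^{2,p}$ for all $p<\infty$, with $H=\sigma h$ almost everywhere. It is *decomposed* if its image is connected and $\Sigma$ is covered by compact connected pieces $P_1,\dots,P_k$ with disjoint interiors such that:

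- $\iota$ is injective on each piece, and the frontier of each piece misses $\Gamma$;
- for $j\ge2$, the piece $P_j$ is orientable and its image lies in an open ball.

Such a surface is smooth away from $\Gamma$. If $k=1$, it is a connected $h$-boundary.

**Lemma 2.2.** *Let $e$ be a smooth function on an immersed surface. Suppose that near $\operatorname{supp}e$ the surface is smooth, satisfies $|\nabla^jA|\le C_j\rho^{-1-j}$, and has a tubular neighbourhood of radius $\rho\le1$ that meets no other sheet. Then a conformal change $e^{2\phi}g$ with $\|\phi\|_{C^m}\le C\rho^{-m}\|e\|_{C^m}$ replaces $H$ by $H-e$.*

*Proof.* The new mean curvature is $e^{-\phi}(H+2\partial_\nu\phi)$. In Fermi coordinates $(x,t)$, take $\phi=-\frac12e(x)\,t$, cut off at $|t|\sim\rho$. ∎

### 2.2 Four-noids

On a surface with planar or catenoidal ends, a function has *weight $\mu$* if its $L^8$ averages on the annuli $\{r\sim R\}$ are $O(R^\mu)$. For functions in the domain of an operator we require the same of $r\nabla u$ and $r^2\nabla^2u$.

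**Lemma 2.3.** *There is a nonempty open rotation-invariant set $\mathcal U\subset(S^2)^4$ such that the following holds uniformly on a neighbourhood of $\overline{\mathcal U}$. Any three of $\nu_1,\dots,\nu_4$ are independent, and there is a unit vector $\lambda$, with entries close to $\frac12$, such that $\sum\lambda_j\nu_j=0$. There is a complete minimal immersion $N$ of the four-punctured sphere, locally depending smoothly on the $\nu_j$, with these properties.*

*(a) The $j$-th end is a graph over $\nu_j^\perp$ of $\frac{\lambda_j}{2\pi}\log r+\mathrm{const}+O(r^{-1/2})$, with the corresponding bounds on derivatives.*

*(b) $N$ is transverse. It is the union of four embedded sectors, one for each end, whose boundaries consist of simple points.*

*(c) The Jacobi operator has a bounded right inverse from weight $-\frac12$ to weight $\frac32$.*

*Proof.* We start from the Jorge–Meeks surface [JM], with Gauss map $z^3$ and ends at $z^4=1$. Integrating its Weierstrass data gives, up to scale and a reflection,
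$$x_1=\tfrac32\log\Big|\frac{1+z}{1-z}\Big|+\operatorname{Re}\frac z{1+z^2},\qquad x_2=\tfrac32\log\Big|\frac{z+i}{z-i}\Big|+\operatorname{Im}\frac z{1-z^2},\qquad x_3=\operatorname{Re}\frac{1+z^4}{1-z^4}.$$
The three coordinates have the signs of $\operatorname{Re}z$, $\operatorname{Im}z$ and $1-|z|$. Two points with the same image therefore have the same sign pattern.

On $\{0\le\arg z\le\pi/4,\ |z|\le1\}$ the level sets of $x_3$ are arcs. The coordinate $x_1$ is strictly monotone along them, because the second component of the normal does not vanish in the interior. So the immersion is injective on this region. By symmetry, the sectors $|\arg z-j\pi/2|\le\pi/4$ are embedded and their boundaries are simple.

Distinct points with the same sign pattern can have parallel normals only if both lie on $|z|=1$, with arguments differing by $\pi/3$. The planar arc between them turns monotonically through the angle $\pi$, so their images differ. Thus the surface is transverse.

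Bounded Jacobi fields solve $\Delta u+2u=0$ for the pullback of the round metric by $z^3$ [MR]. The $k$-th Fourier mode has eigenvalues $(j+|k|/3)(j+|k|/3+1)$ with $j\ge0$. Hence the only bounded Jacobi fields are the functions $\xi\cdot\nu$. No nonzero one decays like $r^{-3/2}$, so (c) follows from Fredholm theory in weighted spaces [LM]. Property (c) persists under perturbation.

Now rotate and dilate each end slightly, so that the four flux vectors still sum to zero (compare [CR]). Apply the implicit function theorem to displacements that are asymptotically constant on each end. It makes the mean curvature equal to $\varphi\,\xi\cdot\nu$, for a fixed cutoff $\varphi\ge 0$ and some $\xi\in\mathbb R^3$. Balancing of the fluxes gives $\int H\nu=0$, so $\xi=0$.

Choose such fluxes spanning $\mathbb R^3$, and let $\mathcal U$ be a small neighbourhood of the orbit of their directions. Property (b) persists on compact sets. The only new intersections are between opposite ends. They occur where $r$ times the relative tilt is comparable to $\log r$, and there the tilt dominates the slopes $O(1/r)$. So they are transverse. ∎

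### 2.3 Scherk towers

For $0<\alpha<\pi/2$, Scherk's singly periodic surface is
$$T_\alpha=\Big\{\cos^2\alpha\cosh\frac x{\cos\alpha}-\sin^2\alpha\cosh\frac y{\sin\alpha}=\cos z\Big\}.$$
We use the following classical facts [Ka, K2]. It is embedded, has negative curvature, and is symmetric in the planes $z\in\pi\mathbb Z$. These planes cut it into *cells*. Its four wings converge exponentially to half-planes, which are parallel to two planes meeting at angle $2\alpha$. The Gauss map sends each cell conformally onto a hemisphere.

Write $Q(u)=\int|\nabla u|^2-|A|^2u^2$. Constants below are uniform for $\alpha$ in a compact set.

**Lemma 2.4.** *(a) There is a cutoff $\varphi$, compactly supported in the open cell, with the following property. Put $(\omega^0,\omega^1,\omega^2)=\varphi|A|^2(1,\nu_1,\nu_2)$. The matrix $\big(\int\omega^k\nu_l\big)$ is invertible. On the cell, truncated at any large radius,*
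$$Q(u)\ge c\int|\nabla u|^2+|A|^2u^2\qquad\text{whenever }\int u\,\omega^k=0\text{ for }k=0,1,2 .$$

*(b) Let $\vartheta(z)$ rise from $0$ to $1$ across an arbitrarily thin layer about a symmetry plane. There is a smooth $\psi$, compactly supported in the layer, such that the second variation of the area of the layer along $\vartheta e_3+\psi\nu$ is negative.*

*Proof.* (a) On the hemisphere, $Q(u)=\int|\nabla u|^2-2u^2$. The Neumann eigenvalues are $0,2,2,6,\dots$, and the first three eigenfunctions are $1,\nu_1,\nu_2$. This proves (a) for $\varphi=1$ on the whole cell. By compactness it persists for $\varphi$ close to $1$ in $L^2$ of the hemisphere, and under truncation.

(b) Use the field on the layers about $z=0$ and $z=2\pi$ with opposite signs, and use $e_3$ between them. If $u$ is the normal component, then $Q(u)$ is twice the quantity in question.

The function $u_0=\nu_3\mathbf 1_{\{0<z<2\pi\}}$ is Lipschitz and has $Q(u_0)=0$. It is not a critical point of $Q$, because $\partial_z\nu_3\ne0$ on the symmetry curves. A small change of $u_0$ inside the layers, with opposite signs in the two, therefore makes $Q$ negative. Approximate the resulting $\psi$ by a smooth compactly supported function. ∎

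## 3 Proof of Theorem 1.4

Distances, normals and integrals refer to $g_0$ unless stated otherwise.

### 3.1 A stationary cloud of spheres

For small $r_0$ let $S_p=\{d_p=r_0\}$, where $d_p$ is the distance from $p$, and let $\nu=\nabla d_p$. Averaging the area measure of $S_p$ over a uniformly distributed $p$ gives a measure $\mu$ on the unit tangent bundle $SM$. The geodesic flow preserves Liouville measure, so the normalized density of $\mu$ tends smoothly to $1$ as $r_0\to0$.

The *graph* of a function $w$ on $S_p$ is $\{d_p=r_0+w\}$. For a metric $g$, the Euler–Lagrange expression of the $g$-area of this graph is $JH$, where $J>0$. At $w=0$ it is a smooth function $F(g)$ of $(x,\nu)\in SM$ and of the 1-jet of $g$. For a function $F$ on $SM$, define the one-form $\overline F$ by $\int_M\overline F(Y)=\int F\,\nu(Y)\,d\mu$.

**Lemma 3.1.** *For small $r_0$ there is a metric $g_1$, tending smoothly to $g_0$ as $r_0\to0$, with $\overline{F(g_1)}=0$. There is also a finite-dimensional space $\mathcal K$ of smooth symmetric tensors with the following property. For a vector field $X$ and $k\in\mathcal K$, put*
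$$Z=(X,k),\qquad g(Z)=(\exp X)^*(g_1+k),\qquad \mathcal DZ=\tfrac d{dt}\big|_{t=0}F(g(tZ)).$$
*Then $Z\mapsto\overline{\mathcal DZ}$ has a right inverse that gains two derivatives in Hölder spaces.*

*Proof.* Normalize $\mu$ to have mass $\operatorname{Vol}(M)$. The mean $g$-area of the spheres is $\int_MW(x,g(x))$ for a smooth function $W$. Put $\widetilde W=W-\frac23\sqrt{\det g}$. For uniform density, averaging over planes gives
$$\widetilde W(g_0+k)=\tfrac13+\tfrac1{15}|\mathring k|^2-\tfrac1{36}(\operatorname{tr}k)^2+O(|k|^3),$$
where $\mathring k$ is the trace-free part. This critical point is nondegenerate. So for small $r_0$ there is a nearby critical point $g_1(x)$, depending smoothly on $x$.

Volume is invariant under diffeomorphisms, so $\int\overline{F(g)}(Y)=\int\partial\widetilde W_g(\mathcal L_Yg)$. This vanishes at $g_1$, and
$$\int\overline{\mathcal DZ}(Y)=\int\partial^2\widetilde W_{g_1}(\mathcal L_Xg_1+k,\ \mathcal L_Yg_1).$$
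On $\xi\otimes X+X\otimes\xi$ with $|\xi|=1$, the quadratic form above equals $\frac2{15}|X|^2-\frac1{15}(X\cdot\xi)^2>0$. The operator is therefore elliptic in $X$.

An element of its cokernel that annihilates every tensor $k$ is a Killing field of $g_1$, and there is none for small $r_0$. Hence finitely many tensors span the cokernel. ∎

Fix $r_0$. From now on constants may depend on it.

### 3.2 Spheres and junctions

For a large integer $K$ put
$$d=K^{-3/4},\quad n=Kd,\quad D=K^{10^{-5}},\quad\delta=Dd^2,\quad\ell=D^{14}d,\quad b=K^{-1.3},\quad\theta=K^{-0.51}.$$
Cover $M$ by balls $B$ of radius $d$, whose centres $x_B$ form a maximal $d/20$-separated set. Take a partition of unity $\chi_B$ at scale $d$, supported in $\frac14B$, with $\chi_B=1$ on $\frac1{100}B$. Within each ball we use normal coordinates.

Given spheres $S_i=S_{p_i}$, let $I_B$ index those that meet $B$. For $i\in I_B$ put
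$$\nu_{iB}=\nabla d_{p_i}(x_B),\qquad t_{iB}=\frac{r_0-d_{p_i}(x_B)}d\in(-1,1).$$

A *junction* $e$ consists of four spheres and a point $x_e$ within $C\delta$ of all four, such that their normals $\nu_{ej}$ at $x_e$ lie in a small neighbourhood of $\mathcal U$. Its weights $\lambda_{ej}$ are those of Lemma 2.3.

**Lemma 3.2.** *For large $K$ one can choose at most $K$ spheres, and a set of junctions among them, so that the following hold.*

*(a) Wherever two spheres are within distance $Cb$, their tangent planes make an angle at least $c\theta$.*

*(b) The ball $B_{10b}(x_e)$ meets only the four spheres of $e$, and distinct junction points are $5b$ apart. Each sphere has at most $CD$ junctions in each ball $B$.*

*(c) For a Lipschitz function $\varphi(\nu,t)$, the sum $\sum_{i\in I_B}\varphi(\nu_{iB},t_{iB})$ differs from its expectation for $K$ uniformly distributed centres by at most $K^{-0.005}n\|\varphi\|_{\rm Lip}$.*

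*(d) For any numbers $(w_i)_{i\in I_B}$,*
$$\min_{Y\in\mathbb R^3,\ a\in\mathbb R}\ \sum_{i\in I_B}|w_i-Y\cdot\nu_{iB}-a\,t_{iB}|^2\le\frac CD\sum_e\Big|\sum_j\lambda_{ej}w_{e_j}\Big|^2+Cd^2\sum_{i\in I_B}w_i^2 .$$
*Here $e$ runs over the junctions in $CB$ whose spheres $e_1,\dots,e_4$ belong to $I_B$.*

The proof is in §6. Write $\mathcal S=\bigsqcup S_i$.

### 3.3 The linear problem

Let $g=g(Z)$, where $\|Z\|_{C^2}\le D^{-2}$ and $\|Z\|_{C^3}\le1/d$. The principal part of the linearization of $JH$ at $w=0$ is $-\operatorname{div}(\mathbf a\nabla w)$, where $\mathbf a$ is uniformly Lipschitz and close to the identity.

On the $j$-th sphere of a junction $e$, freeze $\mathbf a$ at the foot point of $x_e$, and call the result $\mathbf a_0$. Let $|x|$ be the associated distance from that point. Let $G_{ej}$ be the fundamental solution of $\operatorname{div}(\mathbf a_0\nabla\cdot)$ that vanishes on $|x|=b$, smoothed radially on $|x|\le b/4$. Put
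$$\beta_{ej}=\operatorname{div}(\mathbf a_0\nabla G_{ej}),\qquad\Lambda_ew=\sum_j\lambda_{ej}\int\beta_{ej}w .$$
The *junction discs* are the sets $|x|\le b$.

Let $\varrho(x)$ be the distance from $x\in S_i$ to the junction points of $S_i$, truncated to the interval $[b,d]$. Let $[q](x)$ be $\varrho^2$ times the $L^8$ average of $q$ on the disc of radius $\varrho$ about $x$. For a function $q$ on $\mathcal S$ and a family $s=(s_e)$, define
$$\|q\|^2=\max_B\frac1n\sum_{i\in I_B}\sup_{S_i\cap B}[q]^2,\qquad\|s\|^2=\max_B\frac1{nD}\sum_{x_e\in B}|s_e|^2,\qquad\langle q\rangle_B=\frac1{nd^2}\int_{\mathcal S}\chi_B\,q\,\nu .$$
Define $\|w\|_2$ in the same way as $\|q\|$, with $|w|+\varrho|\nabla w|+[\nabla^2w]$ in place of $[q]$. By Lemma 3.2(b),
$$|\langle q\rangle_B|\le CD\log K\cdot d^{-2}\|q\|.$$

The next lemma says that a displacement of low energy is locally a translation of all the sheets. Let $w_{iB}$ be the mean of $w$ over $S_i\cap CB$.

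**Lemma 3.3.** *For $w\in H^1(\mathcal S)$ there are vectors $Y_B$ with $nd^2\sum_B|Y_B|^2\le C\int w^2$ and*
$$\sum_B\sum_{i\in I_B}|w_{iB}-Y_B\cdot\nu_{iB}|^2+n\max_B|Y_B|^2\le C\mathcal E_0,$$
*where $\mathcal E_0=\log K\int|\nabla w|^2+\int w^2+\sum_e|\Lambda_ew|^2$.*

*Proof.* In two dimensions, the means of $w$ at the scales $b$ and $d$ differ by at most $C(\log K)^{1/2}\|\nabla w\|_{L^2}$. So Lemma 3.2(b) and (d) give least squares fits $(Y_B,a_B)$ with
$$\sum_B\sum_{i\in I_B}|w_{iB}-Y_B\cdot\nu_{iB}-a_Bt_{iB}|^2\le C\mathcal E_0 .$$

Put $Y_B(x)=Y_B+a_B(x-x_B)/d$. By Lemma 3.2(c), the spheres common to two neighbouring balls determine such a field. Therefore $n\sum|Y_B(\cdot)-Y_{B'}(\cdot)|^2\le C\mathcal E_0$, where the sum is over neighbours and the norm is the supremum on the overlap. The field $Y=\sum\chi_BY_B(\cdot)$ then satisfies
$$K\int_M\big|\nabla Y-\tfrac13(\operatorname{div}Y)\,\mathrm{Id}\big|^2+|Y|^2\le C\mathcal E_0 .$$

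The identity $\int(\operatorname{div}Y)^2=\int\operatorname{tr}\big((\nabla Y)^2\big)+\operatorname{Ric}(Y,Y)$ gives the same bound for $K\int|\nabla Y|^2$. This controls $n\sum a_B^2$. The embedding $H^1(M)\subset L^6$ controls $n\max|Y_B|^2$. ∎

**Proposition 3.4.** *Fix $C_0$. Suppose that*
$$\|q\|\le C_0d^2,\qquad|\langle q\rangle_B|\le D^{-3},\qquad\|s\|\le C_0\delta,\qquad(\log K)^{-2}\le\kappa_e\le1.\tag{3.1}$$
*For large $K$ there are $Z'$, $w$ and $\tau$, depending continuously on the data, such that*
$$-\operatorname{div}(\mathbf a\nabla w)+\ell^{-2}w+\sum_{e,j}\tau_e\lambda_{ej}\beta_{ej}=q-\mathcal DZ',\qquad\tau_e=\kappa_e(\Lambda_ew-s_e),\tag{3.2}$$
$$\|Z'\|_{C^2}\le D^{-2},\qquad\|Z'\|_{C^3}\le1/d,\qquad\|w\|_2+\|\tau\|\le D^{24}d^2 .$$
*The term $Z'$ lies in a finite-dimensional space $\mathcal Z$ that depends only on $K$.*

*Proof.* Let $\tilde\chi_B$ be a bump of integral one, supported where $\chi_B=1$. Use Lemma 3.1 to solve
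$$\overline{\mathcal DZ'}=\sum_Bd^3\langle q\rangle_B\,\tilde\chi_B .$$
Schauder estimates with exponent $10^{-5}$ give the bounds on $Z'$. By Lemma 3.2(c), the function $q'=q-\mathcal DZ'$ satisfies $|\langle q'\rangle_B|\le CK^{-0.005}\le d/\ell$. The equation for $w$ is coercive, so it has a unique solution.

Fix $B_0$. Choose a weight $\omega$, comparable to $e^{-c\operatorname{dist}(\cdot,B_0)/\ell}$, that is constant near each junction and has $|\nabla\omega|\le\omega/10\ell$. Put $u=\omega w$ and
$$\mathcal E=\int|\nabla u|^2+\ell^{-2}u^2+\sum_e\kappa_e|\Lambda_eu|^2 .$$
Testing (3.2) with $\omega u$ gives
$$c\,\mathcal E\le\sum_e\kappa_e\,\omega(x_e)\,s_e\,\Lambda_eu+\int q'\omega u .$$

Let $Y_B$ be the vectors of Lemma 3.3 for $u$, and let $\omega_B=\omega(x_B)$. Split
$$\int\chi_Bq'\omega u=\int\chi_Bq'\,(\omega u-\omega_BY_B\cdot\nu)+nd^2\,\omega_B\,Y_B\cdot\langle q'\rangle_B .$$
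On each sheet, $\chi_Bq'$ has norm at most $CD(\log K)^2\sup[q']$ in $L^1$ and in the dual of the scale-invariant $H^1$ norm. Also $n(d/\ell)^2\sum|Y_B|^2\le C\mathcal E$. Lemma 3.3 and Cauchy–Schwarz therefore give
$$c\,\mathcal E\le CD^{3/2}d^2\Big(n\sum_B\omega_B^2\Big)^{1/2}\mathcal E^{1/2}.$$
Since $\sum\omega_B^2\le C(\ell/d)^3$, we obtain $\mathcal E\le CD^{45}nd^4$.

This bounds $\sum\tau_e^2$ near $B_0$. By Lemma 3.3 it also bounds $\sum_iw_{iB_0}^2$, up to a power of $\log K$. On a single sheet, Green's formula bounds $\sup_{B_0}|w|$ by the $L^2$ average of $w$ on $2B_0$, plus $C\log K\sum|\tau_e|$, plus $CD(\log K)^2\sup[q']$. Local $W^{2,8}$ estimates at scale $\varrho$ finish the proof. ∎

### 3.4 Inserting the four-noids

Our unknown is $\mathbf u=(Z,q,s,\kappa,y,\psi)$. Here $y_e$ is the position of the centre of the four-noid relative to $x_e$, and $\psi_e$ is a function of weight $-\frac12$ on the four-punctured sphere. Let $\mathcal C$ be the convex set defined by (3.1) and by
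$$Z\in\mathcal Z,\qquad\|Z\|_{C^2}\le D^{-2},\qquad\|Z\|_{C^3}\le1/d,\qquad\|y\|,\ \|\psi\|\le D^{25}d^2 .$$
Given $\mathbf u\in\mathcal C$, use the metric $g(Z)$ and the function $h\circ\exp X$, still written $h$. Let $(Z',w,\tau)$ be given by Proposition 3.4. Then
$$|w|+\varrho|\nabla w|\le Cn^{1/2}D^{24}d^2\le K^{-1.37}.\tag{3.3}$$

**The surface $\Sigma_{\mathbf u}$.** Outside the junction discs we take the graph of $w$.

At a junction, divide all lengths, including $w,\tau,y,\psi$, by $b$, and drop the index $e$. Let $\eta$ be the sum of $|\tau|$, $|y|$, the norm of $\psi$, $\delta/b$, and the $W^{2,8}$ norms of $w$ on the four discs. Then
$$K^{-0.2}\le\eta\le K^{-0.07},\qquad\|(b\,\eta_e)\|\le CD^{25}d^2 .$$
In these units the metric has derivatives $O(b)$, the prescribed curvature is $O(b)$, and $b\le\eta^2$.

Put $v_j=w-\tau\lambda_jG_j$. Let $y_j$ be the foot point of $y$ on the $j$-th sphere, and let $l_j$ be the first-order Taylor polynomial of $v_j$ at $y_j$. Let $N$ be the four-noid, for the inner product $g(y)$, whose limiting tangent planes have the slopes of the $l_j$. Scale it so that its flux covectors are $\lambda_j\nu_j+O(\eta)$. We use the surface $y+\tau N$, where $\tau$ may have either sign.

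Write $r=|\tau|+|x-y|$. For $r\ge R|\tau|$, with $R$ a large constant, the $j$-th end is the graph of a function $N_j$. By Lemma 2.3(a), on $\frac12\le|x|\le1$,
$$l_j+\tau\lambda_jG_j-N_j=m_j+O(\eta^{3/2})\quad\text{in }C^2,\qquad m_j=v_j(y_j)-\operatorname{ht}_j(y)-\tau\lambda_j\Theta_j .\tag{3.4}$$
Here $\operatorname{ht}_j(y)=\nu_j\cdot y+O(\delta/b)$ is the height of $y$ over the sphere. The coefficient $\Theta_j$ is continuous in $\mathbf u$ where $\tau\ne0$, and comparable to $\log(1/|\tau|)$.

Call $\{r\le|\tau|^{1/2}\}$ the *core*. Let $L$ be the linearized mean curvature operator of $N$, for displacements along a transversal field that equals the graph direction on the ends. Put $\phi=L^{-1}(\mathbf 1_{\rm core}\psi)$, using Lemma 2.3(c). Displace $y+\tau N$ by
$$U=\chi_1\,(v_j-l_j)+|\tau|^{8/5}\phi,$$
where the cutoff $\chi_1$ vanishes for $r\le R|\tau|$ and equals $1$ for $r\ge2R|\tau|$. Finally, interpolate with the graph of $w$ by a cutoff $\chi_0$ that equals $1$ on $|x|\le\frac12$ and $0$ on $|x|\ge\frac34$. If $\tau=0$, the four-noid is replaced by four planes through $y$, and $U=v_j-l_j$.

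Morrey's inequality shows that $v_j-l_j$ is $O(\eta r^{7/4})$ in scale-invariant $W^{2,8}$ norms. In the same norms, $|\tau|^{8/5}\phi=O(\eta|\tau|^{1/10}r^{3/2})$.

**Transversality and pieces.** Within a junction, $\Sigma_{\mathbf u}$ is a small scale-invariant $C^1$ perturbation of the model. So Lemma 2.3(b) applies, and by Lemma 3.2(b) no other sheet enters.

Elsewhere, suppose the graphs over $S_i$ and $S_{i'}$ meet at a point where the spheres make the angle $\vartheta\ge c\theta$. We compare the slope of $w$ on $S_i$ with $\vartheta$.

- If $\varrho=d$ there, the slope is at most $K^{-0.62}\ll\theta$.
- Otherwise $S_i$ has a junction within distance $\varrho$. If $S_{i'}$ belongs to it, then $\vartheta\ge c$. If not, Lemma 3.2(b) gives $\vartheta\varrho\ge cb$. In both cases (3.3) bounds the slope by $CK^{-0.07}\vartheta$.

The same holds on $S_{i'}$, so $\Sigma_{\mathbf u}$ is transverse.

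We colour it by modifying the mod 2 sum of the balls bounded by the spheres. The $i$-th piece consists of the graph over $S_i$ together with the adjacent sectors of the four-noids. The image is connected by Lemma 3.2(c). Thus the conditions on the decomposition in Definition 2.1 hold.

**The error.** Outside the cores put $\mathcal R=J(H-\sigma h)$. We claim that, in the original units,
$$\mathcal R=F(g_1)+\mathcal DZ-J\sigma h-\operatorname{div}(\mathbf a\nabla w)+\sum\tau_e\lambda_{ej}\beta_{ej}+\sum m_{ej}\operatorname{div}(\mathbf a\nabla\chi_0)+E,\tag{3.5}$$
where $\|E\|\le CD^{-4}d^2$ and $|\langle E\rangle_B|\le CD^{-4}$.

Outside the junction discs, Taylor expansion gives
$$|E|\le C\|Z\|_{C^2}^2+C(|w|+|\nabla w|)|\nabla^2w|+C|\nabla w|+C|w|/d .$$

In a rescaled disc, $N_j$ has slope $O(\eta+|\tau|/r)$, Hessian $O(|\tau|/r^2+b)$ and mean curvature $O(b)$. Moreover $L\phi=0$ outside the core. So on $\{r\ge|\tau|^{1/2},\ |x|\le\frac12\}$ we have $JH=-\operatorname{div}(\mathbf a\nabla v_j)$, up to $O(\eta^{3/2})$ in $L^8$. On the remaining annulus, (3.4) shows that the graph function is $w-\chi_0m_j+O(\eta^{3/2}+\eta|\tau|^{1/10})$.

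Apart from the term $O(\|Z\|_{C^2}^2)$, all these errors have norm at most $K^{-0.005}D^{26}d^2$. This proves (3.5).

On a rescaled core, the same bounds on $U$ give
$$H-\sigma h=|\tau|^{-2/5}\psi+O(\eta r^{-1/4})\tag{3.6}$$
in scale-invariant $L^8$ averages.

### 3.5 The fixed point

Define $\mathbf u^+$ as follows.

- Put $Z^+=Z'$.
- Put $q^+=0$ on the discs $\{r\le|\tau|^{1/2}\}$. Elsewhere put $q^+=q-\mathcal DZ'+\mathcal DZ+\sum m_{ej}\operatorname{div}(\mathbf a\nabla\chi_0)-\mathcal R$.
- In rescaled units, put $\psi^+=\mathbf 1_{\rm core}\big(\psi-|\tau|^{2/5}(H-\sigma h)\big)$. If $\tau=0$, put $\psi^+=0$.
- Determine $y^+$ by $\sum_j\big(m_j-\nu_j\cdot(y^+-y)\big)\nu_j=0$.
- With $\Theta=\sum_j\lambda_j^2\big(\Theta_j+\int\beta_jG_j\big)$, put $1/\kappa^+=\min\{\Theta,(\log K)^2\}$, where $\Theta=\infty$ if $\tau=0$.
- Put $s^+=\Lambda_ew-\tau/\kappa^+-\sum_j\lambda_jm_j$.

We check that $\mathbf u^+\in\mathcal C$, for a suitable $C_0$ and large $K$.

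By (3.2) and (3.5), outside the cores
$$q^+=\ell^{-2}w-F(g_1)+J\sigma h-E .$$
Since $\ell^{-2}\|w\|_2\le D^{-4}$, we get $\|q^+\|\le C_0d^2$. The local means of $F(g_1)$ are $O(K^{-0.005})$ by Lemmas 3.1 and 3.2(c). For a constant vector $Y$, the divergence theorem gives
$$\int_{\Sigma_{\mathbf u}}\chi_B\,\sigma h\,\nu\cdot Y=\int_\Omega\operatorname{div}(\chi_BhY)=O(d^2),$$
where both sides refer to $g(Z)$. Together with (3.3) and the small area of the junctions, this gives $\langle J\sigma h\rangle_B=O(K^{-0.07})$. Hence $|\langle q^+\rangle_B|\le D^{-3}$.

By (3.6), the norm of $\psi_e^+$ is at most $C\eta|\tau|^{1/40}$. By (3.4), $\|y^+\|\le C\log K\cdot D^{24}d^2$.

Finally, up to a negligible term that arises when $\Theta>(\log K)^2$,
$$s^+=\sum_j\lambda_j\Big(\int\beta_jv_j-v_j(y_j)\Big)+\sum_j\lambda_j\operatorname{ht}_j(y).$$
In the original units the second sum is $O(\delta)$, because $\sum\lambda_j\nu_j=0$. By the mean value formula and (3.2), the first sum has norm at most $C\|q\|+K^{-0.05}D^{25}d^2=o(\delta)$. Hence $\|s^+\|\le C_0\delta$.

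Give $q$ and $\psi$ the weak topology of $L^8_{\rm loc}$. Then $\mathcal C$ is compact and metrizable. The map $\mathbf u\mapsto\mathbf u^+$ is continuous, for three reasons.

- Mean curvature is linear in second derivatives, and first derivatives converge uniformly.
- The signs $\sigma$ converge almost everywhere, by transversality.
- As $\tau_e\to0$, we have $\psi_e^+\to0$, and $q^+$ stays bounded in $L^8$ and converges weakly away from the centre.

The Schauder–Tychonoff theorem gives a fixed point. At a fixed point $\sum m_j\nu_j=0$, so $m$ is a multiple of $\lambda$. Comparing $s^+=s$ with (3.2) gives $\sum\lambda_jm_j=0$. Thus $m=0$. The equations $q^+=q$ and $\psi^+=\psi$ now say that $H=\sigma h$ everywhere.

Push $\Sigma_{\mathbf u}$ forward by $\exp X$. The result is a decomposed checkerboard $h$-surface for $g_1+k$. As $K\to\infty$, we have $k\to0$ in $\mathcal K$. By Lemma 3.2(c), $K^{-1}$ times the varifold of the surface tends to the varifold of $\mu$. A diagonal sequence with $r_0\to0$ proves Theorem 1.4. ∎

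## 4 Proof of Theorem 1.5

It suffices to reduce the number of pieces by one, with arbitrarily small changes of the metric in $C^m$ and of the varifold. The theorem then follows by induction.

Renumber the later pieces so that $P_2$ meets $P_1$. The double points between $P_1$ and $P_2$ form a disjoint union $\gamma$ of embedded closed curves. If $\gamma$ is empty, we simply merge the two pieces. Otherwise, both pieces are two-sided along $\gamma$, because $P_2$ is orientable and lies in a ball. We describe the construction for one component of $\gamma$, and carry it out on all components at once.

Let $\epsilon$ be small, and put
$$\beta=\frac1{100(m+3)},\quad\rho=\epsilon^{4\beta},\quad\kappa=\frac\epsilon\rho,\quad\eta=\epsilon^{\beta/4},\quad\eta'=\epsilon^{\beta/5},\quad R=\log^2\frac1\epsilon .$$
We work in the metric $\epsilon^{-2}g$, so the equation is $H=\epsilon\sigma h$. The notation $a\lessapprox a'$ means that $a\le C_t\epsilon^{-t}a'$ for every $t>0$, and $O_*$ is the corresponding $O$-symbol. Let $d_\Gamma$ be the distance to $\Gamma$, and $r$ the distance to $\gamma$.

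### 4.1 Approximate surfaces

The surface $\Sigma$ is $C^{1,a}$ for every $a<1$, and it solves a smooth equation off $\Gamma$. Mollify it at scale $\epsilon^{-\beta}$, on the set $d_\Gamma\le C\epsilon^{-\beta}$ only. By interior estimates, the result satisfies
$$|\nabla^kA|\lessapprox\epsilon\,(\epsilon^{-\beta}+d_\Gamma)^{-k}.$$

Let $2\alpha$ be the angle between the two sheets along the new curve $\gamma$, and let $P(\alpha)=\int\nu_3^2>0$ over one period of $T_\alpha$. Parametrize $\gamma$ by $s\in\mathbb R/2\pi N_0\mathbb Z$, where $N_0\sim1/\epsilon$ is an integer, so that its speed $l(s)$ satisfies
$$l(s)^2P(\alpha(s))=\text{const}.\tag{4.1}$$
Let $e_1,e_2$ be the unit normals of $\gamma$ that bisect the sheets. Use the coordinates
$$(x,y,s)\mapsto\exp_{\gamma(s)}\big(l(s)(xe_1+ye_2)\big).$$
On $r\le2R$ the metric is $l^2(dx^2+dy^2+ds^2)+O_*(\epsilon)$, and the sheets are $O_*(\epsilon)$-close to planes. These errors, and also $\alpha'$ and $l'$, have $k$-th $s$-derivatives $O_*(\epsilon^{1+k\beta})$.

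Parametrize the towers by maps $f_\alpha$ defined on the fixed tower $T_{\pi/4}$. We choose them smooth in $\alpha$, equivariant, and height-preserving on the wings and near the symmetry planes. Flatten the wings on $R/2\le r\le R$, at a cost $O(\epsilon^{100})$. Fix layers about the symmetry planes that are disjoint from the cutoffs of Lemma 2.4(a).

Our parameters are the displacements $\zeta_i$ of the $2N_0$ cells along the axis. Put $\Delta_i=\zeta_i-\zeta_{i-1}$, and require
$$|\Delta|^2=\sum_i\Delta_i^2\le\eta^2 .$$
Modulo the common shift by $2\pi N_0$, this parameter set is compact. Let $\zeta(z)$ equal $\zeta_i$ on the $i$-th cell, interpolated across the layers by a fixed profile $\vartheta$. The *core* is the image of
$$p\mapsto f_{\alpha(s)}(p)+\zeta(z)e_3,\qquad z=z(p),\quad s=z+\zeta(z),\quad r\le R .$$

Near $r=R$, the core consists of four strips that do not depend on $\zeta$. They are offset from the sheets by bounded vectors. Extend these vectors along the four half-sheets by averaging at scale $\epsilon^{-\beta}+r$, and cut them off at $r\sim c/\epsilon$. The extensions have $k$-th derivatives $O_*\big(\epsilon(\epsilon^{-\beta}+r)^{1-k}\big)$ for $k\ge1$. Displace the half-sheets by them, and join these to the core on $R\le r\le2R$.

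Call the resulting surface, including the later pieces, $S_\zeta$. It inherits a colouring, and outside the core it is independent of $\zeta$. For constant $\zeta$,
$$|H-f|\lessapprox\frac{\epsilon^{1-\beta}}{\epsilon^{-\beta}+d_\Gamma}\tag{4.2}$$
for every $f=O(\epsilon)$ that equals $\epsilon\sigma h+O(\epsilon^2)$ where $d_\Gamma\ge CR$. For general $\zeta$ there is an additional error $O(|\Delta_i|)$ in the $i$-th layer.

### 4.2 Convexity across the tower

Let $S$ be the surface for the constant parameter $\zeta_0$. We have $|\zeta_i-\zeta_0|\le C\eta\epsilon^{-1/2}$. So we can parametrize $S_\zeta$ by $S$, sliding in the $s$-direction and cutting the sliding off at $r\sim\epsilon^{-1/2}$. Identify vectors by parallel transport. The differential of this parametrization is then $O_*(\eta)$-close to the identity in $C^2$.

Let $\omega_i^k$ be the functions of Lemma 2.4(a) on the $i$-th cell. Given horizontal vectors $\xi_i\in\mathbb R^2$, take the vector field of least Dirichlet energy along $S$ that equals $\xi_i$ near $\operatorname{supp}\omega_i^k$ and is supported on the part $r\le1/\kappa$ of the merged piece. Mollify it at a small fixed scale, and call it $\hat\xi$. We use the displacements
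$$V=\hat\xi+w\nu,\qquad\int w\,\omega_i^k=0\quad\text{for all }i,k.$$

Let $\|V\|_1^2$ be the sum of $\int|\nabla\cdot|^2+\kappa^2|\cdot|^2$ over the two summands. Let $\|V\|_2^2$ be $\|V\|_1^2$ plus the sum of $\|\nabla^2V\|_{L^4}^2$ over a cover by unit discs. The trace inequality on the curves of $\Gamma$ and the two-dimensional Sobolev inequality give
$$\int_{d_\Gamma\le t}|V|^2\lessapprox\frac t\kappa\|V\|_1^2\quad(t\ge1),\qquad\sup\big(|V|+|\nabla V|\big)\lessapprox\|V\|_2 .\tag{4.3}$$

Choose a cutoff $\chi$ at scale $1/\kappa$ that vanishes for $d_\Gamma\le C/\kappa$ and equals $1$ for $d_\Gamma\ge2C/\kappa$. Its support is disjoint from that of $\hat\xi$. Let $S_{\zeta,V}$ be $S_\zeta$ displaced by $\exp V$, with colouring $\Omega$. Put
$$\mathcal A(\zeta,V)=\operatorname{Area}(S_{\zeta,V})+\frac{\kappa^2}2\int\chi|V|^2,\qquad\mathcal F=\mathcal A-\epsilon\int_\Omega h .$$
The penalty term will be absorbed into the metric in §4.6.

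**Lemma 4.1.** *If $\|V\|_2\le\eta'$, then $\|W\|_1^2\lessapprox d_V^2\mathcal A(W,W)$ for every admissible $W$.*

*Proof.* The area integrand is a smooth function of $\nabla V$ and $\epsilon V$. So its Hessian differs from the Hessian at $(\zeta_0,0)$ by $O_*(\eta')\|W\|_1^2$, and we may work at that point.

Write $W=\hat\xi+w\nu$ and $u=W\cdot\nu$. We have $|H|\lessapprox\epsilon$ everywhere, and $|A|\lessapprox\epsilon$ off the core. The second variation formula and (4.3) give
$$d^2\mathcal A(W,W)=Q(u)+\kappa^2\int\chi u^2+O_*(\rho)\|W\|_1^2 .$$

On the $i$-th cell, $u_i=u-\xi_i\cdot\nu$ is orthogonal to the $\omega_i^k$. On the model cell, $\xi_i\cdot\nu$ is a Jacobi field with Neumann boundary values, up to an exponentially small error at $r=R$. Freezing the coefficients in all the cells costs $O_*(\epsilon/\kappa)\|W\|_1^2$, by (4.3). Lemma 2.4(a) therefore gives $\mathcal N\lessapprox d^2\mathcal A(W,W)+\rho^{1/2}\|W\|_1^2$, where
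$$\mathcal N=\sum_i\|u_i\|^2_{H^1(\text{cell }i)}+\int_{S\setminus\text{core}}|\nabla u|^2+\kappa^2\int\chi u^2 .$$

It remains to show that $\|W\|_1^2\lessapprox\mathcal N+\rho\|W\|_1^2$. All the bounds in the next two paragraphs are understood up to the error $O_*(\rho)\|W\|_1^2$.

The region $\{\chi<1\}$ has width $O(1/\kappa)$, so Poincaré's inequality gives $\kappa^2\int u^2\lessapprox\mathcal N$. On the common boundary of two cells the normal spans the horizontal plane. Comparing the traces of $u_i$ and $u_{i+1}$ there gives $\sum|\xi_{i+1}-\xi_i|^2\lessapprox\mathcal N$.

We now build a competitor for $\hat\xi$. On the core, interpolate the $\xi_i$. For $r\ge R$, on all four wings, take the horizontal vector whose components normal to two fixed adjacent wings are the values of $u$ on those wings at $(r,s)$. Patch the two definitions near $r=R$, and cut off at $r\sim1/\kappa$. This field has energy $O_*(\mathcal N)$, so the same is true of $\hat\xi$. The bound for $w=u-\hat\xi\cdot\nu$ follows. ∎

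### 4.3 Minimizing across the tower

Tangencies between the tower and later pieces may prevent $\mathcal F$ from being differentiable. For a coloured immersion, let $\mathfrak F$ be the set of functions $f$ with $|f|\le\epsilon|h|$ and with $f=\epsilon\sigma h$ at the simple points. It is convex and weakly compact.

Suppose the surface moves with velocity $\dot x$. Estimating the volume swept out by the non-simple points shows that every limit of difference quotients of $\epsilon\int_\Omega h$ has the form
$$\mathcal L_f(\dot x)=\int f\,\dot x\cdot\nu\qquad\text{for some }f\in\mathfrak F .$$

Put $E(\zeta)=\min\{\mathcal F(\zeta,V):\|V\|_2\le\eta'\}$. The minimum exists, because the ball is compact in $C^1$.

**Lemma 4.2.** *Every minimizer has $\|V\|_2\lessapprox\eta$, and $d_V\mathcal A=\mathcal L_f$ on admissible displacements for some $f\in\mathfrak F$. In particular, for constants $c_i^k$ and a Jacobian factor $J=1+o(1)$,*
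$$J(H-f)+\kappa^2\chi w=\sum c_i^k\omega_i^k .\tag{4.4}$$
*The $W^{2,p}$ norm of $V$ on unit discs is at most $C_p\eta'$ for each $p<\infty$. The function $E$ is continuous, and for constant $\zeta$ we have $E(\zeta)\ge\mathcal F(\zeta,0)-O_*(\epsilon^\beta)$.*

*Proof.* Let $V$ be a minimizer. For each $V'$ in the ball, some $f\in\mathfrak F$ satisfies $(d_V\mathcal A-\mathcal L_f)(V'-V)\ge0$. By the minimax theorem, one $f$ works for all $V'$. Fix it, and regard $\mathcal L_f$ as a linear functional. By Lemma 4.1, $V$ is the unique minimizer of $\mathcal A-\mathcal L_f$ on the ball.

We estimate the derivative of this functional at $0$. Since $|V|\le1$, the sign $\sigma$ is unchanged where $d_\Gamma\ge CR$. Sum (4.2) against (4.3) over dyadic values of $d_\Gamma$, recalling that $\Gamma$ has length $O(1/\epsilon)$. The result is
$$O_*(\epsilon^{-\beta}\rho^{1/2})\|W\|_1=O_*(\epsilon^\beta)\|W\|_1 .$$
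Replacing the normal and area element of $S_{\zeta,V}$ by those of $S_\zeta$ costs $O_*(\rho)\|W\|_1$.

In the frozen model, the additional error in the $i$-th layer satisfies $\int H\nu=0$, because the two sides of the layer are only translated. So we may subtract a constant vector from $W$ there, and the layer contributes $O_*(|\Delta_i|)\|\nabla W\|_{L^2(\text{cell})}$. Hence
$$|d_0\mathcal A(W)-\mathcal L_f(W)|\lessapprox(\epsilon^\beta+|\Delta|)\,\|W\|_1 .\tag{4.5}$$
The density of this functional has the same bound in the $\ell^2$ sum of the local $L^4$ norms.

Measure functionals by the sum of these two norms. The Lax–Milgram lemma and local elliptic estimates for $w$ invert $d_0^2\mathcal A$, with a bound $O_*(1)$ into $\|\cdot\|_2$. The multipliers in these local estimates are bounded by testing the equation on single cells. The nonlinear remainder has the form $\operatorname{div}O(|\nabla V|^2)$, plus terms in which $V$ carries a factor $\epsilon$. So it has Lipschitz constant $O_*(\eta')$ on the ball.

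The contraction principle now gives a critical point of $\mathcal A-\mathcal L_f$ of norm $O_*(\eta)$. By convexity it is $V$. Elliptic regularity for (4.4) gives the $W^{2,p}$ bounds. Minimizers lie well inside the ball, so $E$ is continuous. The last claim follows from convexity and from (4.5), applied along the segment from $0$ to $V$. ∎

### 4.4 Maximizing along the tower

**Lemma 4.3.** *The maximum of $E$ is attained at a parameter with $|\Delta|<\eta$.*

*Proof.* Let $V_\zeta=\sum\Delta_i\psi_i\nu$, where $\psi_i$ is the function of Lemma 2.4(b) in the $i$-th layer. This displacement is admissible. We shall find a number $E_*$, independent of $\zeta$, such that
$$\mathcal F(\zeta,V_\zeta)=E_*+\sum_iq_i\Delta_i^2+O_*(\epsilon^\beta+\eta^3),\qquad q_i\le-c<0 .\tag{4.6}$$
Then $E\le E_*-\frac c2\eta^2$ when $|\Delta|=\eta$. For constant $\zeta$, Lemma 4.2 gives $E\ge E_*-o(\eta^2)$. So (4.6) proves the lemma.

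Only the core depends on $\zeta$. We use repeatedly that $\sum|\Delta_i|\le C\epsilon^{-1/2}$.

*Area.* Let $\Xi(p,s)$ be the area density at $p$ of the core with constant parameter that places $p$ at the position $s$. It is periodic in $p$, with $\partial_s\Xi=O_*(\epsilon)$ and $\partial_s^2\Xi=O_*(\epsilon^{1+\beta})$. Let $\mathcal T(s)$ be $l(s)^2$ times the vertical flux through a horizontal section of the truncated tower $T_{\alpha(s)}$.

Expand the area of each layer to second order in $\Delta_i$. The linear coefficient is $\mathcal T+O_*(\epsilon)$, and the quadratic coefficient $q_i$ is negative by Lemma 2.4(b). Since $\zeta'\,dz=ds-dz$, the area of the core is
$$\int\Xi(p,s(p))\,dp-\int\mathcal T(s(z))\,dz+\int\mathcal T(s)\,ds+\sum q_i\Delta_i^2+O_*(\epsilon^{1/2}+\eta^3).$$
The third term does not depend on $\zeta$.

The first variation formula for the field $ze_3$ shows that $2\pi$ times the flux equals $\int(1-\nu_3^2)$ over a period. Therefore, by (4.1),
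$$\int_{\text{period}}\Xi(p,s)\,dp-2\pi\mathcal T(s)=l^2P(\alpha)+O_*(\epsilon)=\text{const}+O_*(\epsilon).$$

Expand the first two terms to first order in $s$ on the $j$-th period, which starts at $s_j$ say. That period contributes
$$\text{const}+G(s_j)+O_*\big(\epsilon^{1+\beta}+\epsilon(|\Delta_{2j}|+|\Delta_{2j+1}|+|\Delta_{2j+2}|)\big).$$
Here $G$ is a function independent of $\zeta$, with $G=O_*(\epsilon)$ and $G'=O_*(\epsilon^{1+\beta})$. The Riemann sum $\sum G(s_j)$ equals $\frac1{2\pi}\int G\,ds+O_*(\epsilon^\beta)$. So the area has the form (4.6).

*Volume.* Near the core, $\mathbf 1_\Omega$ is the mod 2 sum of two indicator functions. One is that of a side of the tower. The other, $\mathbf 1'$, is determined by the later pieces and is independent of $\zeta$.

Over a stretch of length $\epsilon^{-1/2}$, the normal of a later sheet varies by $O_*(\epsilon^{1/2})$. Either its $s$-component stays $O(\epsilon^{1/4})$, or it has a fixed sign and the sheet meets each line parallel to the axis at most once. In both cases the sheet contributes $O_*(\epsilon^{-1/4})$ to the variation of $\mathbf 1'$ in the $s$-direction. So the total such variation on $\{r\le R\}$ is $O_*(\epsilon^{-3/4})$.

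On each period we may thus replace the indicator function of the tower by its average in $s$, which does not depend on $\zeta$. The total change in $\epsilon\int_\Omega h$ is $O_*(\epsilon^{1/4})$. This proves (4.6). ∎

### 4.5 The multipliers are negligible

We first describe the possible tangencies. Consider any displacement of $S_\zeta$ that is $O(\eta')$ in $W^{2,p}$ on unit discs.

Two nearby sheets are uniformly transverse, except when one is the tower and the other is a later piece. The later piece is nearly a plane at unit scale, and it is uniformly transverse to the wings. So a near-tangency can occur only at bounded distance from the axis, where the curvature of the tower is bounded away from zero.

There the difference $\phi$ of the two graph functions, on a box of fixed size, is $O(\epsilon^{\beta/6})$-close in $C^{1,1-2/p}$ to a smooth saddle from a compact family. Choose the coordinates so that this saddle is uniformly convex in $x$ and concave in $y$. Put $\operatorname{sad}(\phi)=\min_x\max_y\phi$.

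**Lemma 4.4.** *Given $N$, take $p$ large. Then:*

*(a) All critical values of $\phi$ are within $C\epsilon^N$ of $\operatorname{sad}(\phi)$.*

*(b) In any unit disc of the surface, the points within distance $t$ of another sheet have area at most $C(t+\epsilon^N)\log\big(2+(t+\epsilon^N)^{-1}\big)$.*

*Proof.* Mollify $\phi$ at scale $\epsilon^N$, and call the result $\tilde\phi$. For large $p$, it is $C^2$-close to the smooth saddle, and it satisfies $|\tilde\phi-\phi|\le\epsilon^N$ and $|\nabla\tilde\phi-\nabla\phi|\le\epsilon^{N/2}$.

So $\tilde\phi$ has a single critical point, with value $\operatorname{sad}(\tilde\phi)$, and every critical point of $\phi$ is within $C\epsilon^{N/2}$ of it. This gives (a). Part (b) is the area bound for the sublevel sets of $|\tilde\phi|$. ∎

**Lemma 4.5.** *At a maximum point of $E$, every minimizer has $\sum|c_i^k|=O(\epsilon^N)$ for all $N$.*

*Proof.* We first compare two minimizers $V,V'$ for the same $\zeta$, with corresponding functions $f,f'$. Put $W=V-V'$. Cover $\{d_\Gamma\le CR\}$ by ambient unit balls, and let $t_j$ be the supremum of $|W|$ over all sheets in the double of the $j$-th ball.

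We have $f-f'=O(\epsilon^2|W|)$, except at points within $Ct_j$ of another sheet, where it is $O(\epsilon)$. By Lemma 4.4(b), for $q>1$ close enough to $1$, the $L^q$ norm of $f-f'$ in the $j$-th ball is at most $\epsilon^{1-\beta}t_j+\epsilon^N$.

Subtract the two equations and test with $W$. Lemma 4.1 gives
$$\|W\|_1^2\lessapprox\epsilon^{1-\beta}\sum t_j^2+\epsilon^{N-1}.$$
The local $L^q$-to-$L^\infty$ estimate for the difference of the equations, together with (4.3), gives
$$\sum t_j^2\lessapprox\kappa^{-1}\|W\|_1^2+\epsilon\sum t_j^2+\epsilon^{N-1}.$$
Since $\epsilon^{1-\beta}/\kappa=\epsilon^{3\beta}$ and $N$ is arbitrary, $\|W\|_1$ is $O(\epsilon^N)$ for all $N$. By interpolation the same is true of $\|W\|_{C^1}$, and hence of the difference of the multipliers.

Now vary $\zeta$ and $\xi$ with bounded velocities $\dot\zeta_i$ and $\dot\xi_i$. Hold $w$ fixed on the parameter domain, apart from the correction of relative size $O_*(\epsilon)$ needed to keep the constraints. The velocity of the surface vanishes on $\operatorname{supp}\chi$, and on $\operatorname{supp}\omega_i^k$ it equals $\dot\xi_i+\dot\zeta_ie_3+o(1)$.

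By Lemma 4.4(b) the non-simple points have area $O(\epsilon^N)$. So by (4.4), all limits of difference quotients of $\mathcal F$ equal
$$\sum_{i,k}c_i^k\Big(\int\omega_i^k\,(\dot\xi_i+\dot\zeta_ie_3)\cdot\nu+o(1)\Big)+O(\epsilon^N).$$
By Lemma 2.4(a) we can choose the velocities so that this is at least $c\sum|c_i^k|-O(\epsilon^N)$. By the first part of the proof, the same choice works for all minimizers. The $\dot\xi$ part contributes nothing, by Lemma 4.2.

Let $V_t$ be a minimizer for $\zeta+t\dot\zeta$. Since the maximum is interior,
$$0\ge E(\zeta+t\dot\zeta)-E(\zeta)\ge\mathcal F(\zeta+t\dot\zeta,V_t)-\mathcal F(\zeta,V_t).$$
Along a sequence $t\downarrow0$, the $V_t$ converge in $C^1$ to a minimizer for $\zeta$. Dividing by $t$ gives $c\sum|c_i^k|\le O(\epsilon^N)$. ∎

### 4.6 Conclusion of the proof

Let $\Sigma^*$ be a minimizer at a maximum point of $E$.

**Removing the penalty.** In the original units, the penalty term in (4.4) is supported at distance at least $c\rho$ from the other sheets, and the displacement there is $O(\epsilon)$. Interior estimates at scale $\rho$ bound this term by $O_*(\epsilon\rho^{-m-2})$ in $C^m$. Lemma 2.2 removes it, by a conformal change of size $O_*(\epsilon\rho^{-2m-2})=o(1)$ in $C^m$.

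In rescaled units we now have $H=\epsilon\sigma h+e$, where $e=O(\epsilon)$ and $\|e\|_{L^1}=O(\epsilon^N)$ for all $N$. At any fixed distance from the other sheets, $\Sigma^*$ is smooth with uniform bounds.

**Removing $e$ and the tangencies.** Put $t=\epsilon^{10m+10}$, and fix $N$ much larger than $10m+10$. Displace $\Sigma^*$ by functions $u$, along a smooth approximation of its normal.

The boxes of §4.5 on a given later sheet can be taken uniformly separated. Choose $\psi$, with bounded derivatives, that vanishes on the tower and equals $\pm1$ on the later sheet in each box. Choose each sign so that the displacement $t\psi$ moves $\operatorname{sad}(\phi)$ away from zero. With $p$ large, consider the convex set
$$|u-t\psi|\le t/10,\qquad\|u\|_{W^{2,p}(\text{unit discs})}\le\epsilon^{1/2}.$$
On this set $|\operatorname{sad}(\phi)|\ge t/2$ in every box. By Lemma 4.4(a) the displaced surface is transverse, so its sign $\sigma_u$ depends continuously on $u$ in $L^p$.

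Let $\chi_1$ vanish within distance $\varrho/2$ of the other sheets of $\Sigma^*$, and equal $1$ beyond distance $\varrho$. We solve
$$J_u(H_u-\epsilon\sigma_uh)+\Lambda\chi_1(u-t\psi)=0,\tag{4.7}$$
where $J_uH_u$ is the Euler–Lagrange expression of area. The constants $\varrho$ and $\Lambda$ will not depend on $\epsilon$. The equation can be rewritten as
$$(\mathcal L_u+\Lambda\chi_1)(u-t\psi)=-t\mathcal L_u\psi-J_0e+\epsilon J_u(\sigma_u-\sigma)h .$$
Here $\mathcal L_u$ is a linear elliptic operator in divergence form, with coefficients uniformly bounded in $W^{1,p}$ on unit discs.

By Lemma 4.4(b), the set $\{\chi_1<1\}$ has small area in each unit disc when $\varrho$ is small. So the bottom of the quadratic form of $\mathcal L_u+\Lambda\chi_1$ tends to infinity as $\varrho\to0$ and $\Lambda\to\infty$. Energy estimates with exponential weights, followed by the local maximum estimate on small discs, give two bounds for the inverse of this operator.

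- It is bounded from uniformly local $L^q$ to $L^\infty$, for every $q>1$.
- For $q=2$, its norm is as small as we wish.

Fix $\varrho$ and $\Lambda$ so that the term $t\mathcal L_u\psi$ contributes at most $t/20$. The term $J_0e$ contributes $o(t)$. So does the last term, by Lemma 4.4(b) with $q$ close to $1$. The right side is $O(\epsilon)$ in $L^p$ on unit discs. Thus freezing $u$ in the coefficients and on the right defines a continuous map of the convex set into itself, for the weak $W^{2,p}$ topology. The Schauder–Tychonoff theorem gives a solution of (4.7).

The last term of (4.7) is $O(t)$. It is supported where the surface is smooth with uniform bounds, so by interpolation it is $O(t^{1/2})$ in $C^m$. In the original units, Lemma 2.2 removes it by a conformal change of size $O(\epsilon^{-2m-1}t^{1/2})=o(1)$ in $C^m$.

We have obtained a checkerboard $h$-surface for a metric close to $g$, and it converges to $\Sigma$ as a varifold when $\epsilon\to0$. The piece formed from $P_1$ and $P_2$ is embedded and connected. The other pieces, and all the frontiers, have only been moved slightly in $C^1$. A later piece that crossed $P_1$ or $P_2$ still crosses the new piece, so the image is connected. The surface is therefore decomposed, with one piece fewer. This proves Theorem 1.5. ∎

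## 5 Proof of Theorem 1.2 and Corollary 1.3

*Proof of Theorem 1.2.* Fix a distance that induces weak convergence of probability measures on the bundle of two-planes. Let $\mathcal G_k$ be the set of metrics $g$ that carry a connected nondegenerate $h$-boundary of area greater than $k$, whose normalized varifold is at distance less than $1/k$ from $\mathfrak L_g$. This set is open, by the implicit function theorem.

Metrics without Killing fields are dense [Eb]. So Theorems 1.4 and 1.5 give a $C^\infty$-dense set of metrics that carry such a boundary $Y$, except that $Y$ may be degenerate.

Multiply the metric by $e^{2a\operatorname{dist}(\cdot,Y)^2}$, cut off away from $Y$. This preserves the induced metric and the mean curvature of $Y$, and shifts its Jacobi operator by $-4a$. For small $a\ne0$, the boundary is nondegenerate.

Thus $\mathcal G_k$ is dense, and the theorem holds on the residual set $\bigcap_k\mathcal G_k$. ∎

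*Proof of Corollary 1.3.* The condition defining $\mathcal G_k$ is also open in the pair $(g,h)$. It is dense in the space of pairs, because it is dense for each $h$. Equidistribution implies that the union of the surfaces is dense. ∎

## 6 Appendix: Proof of Lemma 3.2

Choose $K$ independent uniformly distributed centres. There are at most $CK^4$ pairs consisting of a sphere and a ball. So it suffices to prove each local assertion with failure probability $O(K^{-10})$. Below, $q$ is a large fixed integer.

**Step 1: deleting spheres.** Call two spheres *close* if the distance between their centres is less than $\theta$, or differs from $2r_0$ by less than $\theta^2$. This has probability $O(\theta^2)$. Delete every sphere that is close to another. Since $b\ll\theta^2$, the survivors satisfy (a).

List $q$ deleted spheres of $I_B$, each with a sphere close to it, so that each listed deleted sphere has not appeared earlier. The expected number of such lists is at most $C_q(nK\theta^2)^q=C_q(nK^{-0.02})^q$. By Markov's inequality, at most $nK^{-0.015}$ spheres of $I_B$ are deleted.

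Chernoff's inequality, applied to boxes of side $K^{-0.01}$ in $S^2\times(-1,1)$, now gives (c).

**Step 2: candidates.** Write $z_i=(\nu_{iB},t_{iB})$. A *candidate* of $B$ is an ordered quadruple in $I_B$, taken before the deletion, whose normals lie in $\mathcal U$ and which satisfies
$$\Big|\sum\lambda_jt_j\Big|\le\delta/d=Dn^{-3}.$$
Its first three spheres meet at a point $x_e\in CB$, and the fourth passes within $C\delta$ of that point. So it defines a junction, whose weights differ from $\lambda$ by $O(d)$. We identify junctions that have the same spheres and nearby points. Each junction then comes from boundedly many candidates.

Condition on the set $I_B$, so that the $z_i$ are independent. Let $\Phi$ be a bounded function of quadruples that vanishes off the candidates. Fix two positions $j,j'$, possibly equal. Let $\mathsf N$ be the matrix whose $(i,i')$ entry is the sum of $\Phi(e)-\mathbb E[\Phi(e)\mid z_i,z_{i'}]$ over the quadruples with $e_j=i$ and $e_{j'}=i'$. We claim that
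$$\|\mathsf N\|\le D^{0.9}.\tag{6.1}$$

We use the trace method of Füredi–Komlós [FK]. Expand $\mathbb E\operatorname{tr}(\mathsf N\mathsf N^T)^q$ as a sum over closed chains of $2q$ quadruples, in which consecutive quadruples share a linking index. Read a chain in order, starting from its first link.

Integrating $|\Phi|$ in any one variable gives $O(Dn^{-3})$. So a quadruple with $k\in\{1,2,3\}$ new indices contributes a factor $O(Dn^{k-3})$, and a quadruple with none contributes $O(1)$. Only *fresh* quadruples, those with $k=3$, contribute more than $O(1)$.

A term vanishes unless each fresh quadruple has a non-linking index that appears again. The first later quadruple containing that index is not fresh, and it serves in this way for at most three fresh ones. Thus at most $3q/2$ quadruples are fresh. The expectation is at most $C_qnD^{3q/2}$, and Markov's inequality gives (6.1).

The diagonal case of (6.1) shows that each sphere lies in at most $CD$ candidates of $B$.

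**Step 3: discarding candidates.** Call a candidate *spoiled* if some other sphere, a *witness*, passes within $11b$ of $x_e$ or is close to one of its members. We keep the junctions that come from unspoiled candidates. They involve only surviving spheres and satisfy (b).

We claim that a surviving sphere $S_i$ lies in only $O(1)$ spoiled candidates of $B$. Otherwise we can list $q$ of them, each containing a sphere not seen earlier in the list. For those with three unseen spheres we also list a witness, which is not close to $S_i$. The expected number of choices at each step is bounded as follows.

- With one or two unseen spheres, it is $O(D/n)$.
- With three unseen spheres and an unseen witness, it is $O\big(D(Kb+K\theta^2)\big)$.
- With three unseen spheres, one of them close to a seen witness, it is $O(D\theta^2/d)$.
- With three unseen spheres and a seen witness passing near $x_e$, the point $x_e$ lies near a strip in $S_i$ of area $O(db/\theta)$. The expected number is $O(K^3\delta\cdot db/\theta)=O(Db/\theta d)$.

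Each bound is at most $K^{-0.01}$. Taking $q$ large proves the claim.

**Step 4: proof of (d).** Let $\varphi$ be continuous, with values in $[0,1]$, and positive exactly on $\mathcal U$. Consider the quadratic form
$$D^{-1}\sum_e\varphi(e)\Big|\sum_j\lambda_jw_{e_j}\Big|^2,$$
summed over the unspoiled candidates of $B$. By (6.1) and Step 3, it equals
$$\sum_im(z_i)w_i^2+\frac1n\sum_{i,i'}k(z_i,z_{i'})w_iw_{i'}+o(1)\sum_iw_i^2 .$$
Here $m$ and $k$ are continuous, and they vary in a compact family with the ball. Moreover $m>0$ on $S^2\times[-1,1]$, because each $\lambda_j$ is less than the sum of the others.

The corresponding form on $L^2(S^2\times[-1,1])$ is
$$\int\varphi\,\Big|\sum_j\lambda_jw(z_j)\Big|^2,$$
where the integral is over the hypersurface $\sum\lambda_jt_j=0$ with a positive density. It is a positive multiplication operator plus a compact operator. So it is coercive modulo its kernel, and the kernel consists of continuous functions.

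Extend an element $w$ of the kernel by $W(\lambda\nu,\lambda t)=\lambda w(\nu,t)$. Then $\sum W(v_j)=0$ on an open subset of $\{\sum v_j=0\}\subset(\mathbb R^4)^4$. Replacing $(v_1,v_2)$ by $(v_1+v,v_2-v)$ shows that $W$ is locally affine. By connectedness and homogeneity, $w=Y\cdot\nu+at$.

By (c), the empirical distributions of the $z_i$ converge uniformly in $B$. Since $m$ and $k$ are continuous, the discrete forms are uniformly coercive modulo the same four functions. Passing from the weights of the candidates to those of the junctions costs $Cd^2\sum w_i^2$. This proves (d). ∎
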